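\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\EE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}

\title[Two-component hyperbolicity in dimension three]{Secants, Bergman norms and optimal hyperbolicity for complements of two surfaces in $\PP^3$}
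\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{logarithmic Kobayashi conjecture, Lang's conjecture, entire curve, Demailly--Semple tower, Bergman kernel, Second Main Theorem}

\begin{document}

\begin{abstract}
Let $D\subset\PP^3$ be a very general union of two or more surfaces of prescribed degrees. We prove that $\PP^3\setminus D$ is hyperbolically embedded as soon as
\[
 \deg D\geqslant7,
\]
which is the bound predicted by Kobayashi. In the same range we obtain a Second Main Theorem truncated at level one. Both results follow from a theorem with no genericity assumption: a smooth affine threefold with positive first Betti number is hyperbolically embedded in a normal crossing compactification if all subvarieties of all strata are of log general type. We normalize entire curves by a unit and put an ergodic measure on the resulting compact space. Secants between distinct curves produce a formal surface along almost every curve. A jet differential makes this surface converge, and the variation of Bergman norms shows that it is swept out by entire curves. This is impossible for a measure of maximal mean square norm.
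\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Historical setting}
Kobayashi's logarithmic conjecture \cite{Kobayashi} predicts that the complement of a very general divisor of degree at least $2n+1$ in $\PP^n$ is hyperbolic. Lang's conjecture \cite{Lang}, in its logarithmic form, gives the expected reason: hyperbolicity should hold whenever every subvariety is of log general type. For very general divisors this algebraic condition is accessible by the variational method \cite{Ein,Chen,PacienzaRousseau}. The difficulty lies with transcendental curves.

The problem becomes harder as the number of components drops. Green \cite{Green} treated $2n+1$ hyperplanes. With at least $n+1$ components the complement has a finite map to a torus, and the degeneracy theorem of Noguchi--Winkelmann--Yamanoi \cite{NWY} applies. With fewer components, jet differentials give results in high degree \cite{BrotbekDeng}. In $\PP^3$, for example, Rousseau \cite{Rousseau3} proved algebraic degeneracy outside a generic surface of degree at least $586$. In the plane, Rousseau \cite{Rousseau2} studied two components, and Hou--Wang--Xie \cite{HWX} reached two cubics, a conic with a quintic, and a line with an octic, with effective Second Main Theorems. Xie--Zhao \cite{XieZhao} made the resulting hyperbolicity statements hold on Zariski-open sets.

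Dimension two has now been settled by Guo--Hou--Xie. They prove the logarithmic Green--Griffiths--Lang conjecture \cite{GHX1} and the sharp Second Main Theorem \cite{GHX2} for all surfaces. In higher dimension they reach the degree $2n+1$ for almost every equation; see \cite{GHX3} and the account in \cite[Section~1]{GHX2}. A full-measure statement does not imply a very general one, and it says nothing about reducible divisors, which form a null set. A Second Main Theorem at degree $2n+1$ for $n\geqslant3$ is listed as open in \cite{GHX2}.

Here we reach the degree $2n+1$ in $\PP^3$ for every reducible type, in particular for two components. We do so by proving Lang's hyperbolicity conjecture for affine threefolds with positive first Betti number.

\subsection{What changes in dimension three}
Throughout, $X$ is a smooth connected complex projective threefold, $D=\sum D_i$ is a simple normal crossing divisor, and $U=X\setminus D$. The \emph{strata} are the sets $\bigcap_{i\in I}D_i\setminus\bigcup_{j\notin I}D_j$, including $U$ itself. Entire curves are nonconstant. A property is \emph{very general} if it holds outside a countable union of proper closed subsets of the parameter space.

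On a surface, one differential equation makes a Zariski dense entire curve a leaf of a foliation by curves. On a threefold, one equation still leaves an arbitrary function free. We get around this in three ways.

First, we never take jets along the entire curve. If $u$ is a nonconstant unit on $U$, the relevant curves can be parametrized so that $u\circ f=e^{2\pi iz}$. Two such curves lie in the same fiber of $u$ at every time. Limits of the secants joining them give tangent directions, and then jets of all orders, inside these fibers. The fibers are surfaces, so one differential equation is again enough.

Second, the resulting formal surface has to be controlled along the whole curve. We do this with the Phragm\'en--Lindel\"of principle and use no reduction of singularities of foliations.

Third, we do not try to prove that this surface is algebraic. We show that it is a product, so that the entire curve moves in it.

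Secants of an invariant measure also appear in \cite{GHX1}, for a foliation by curves. Our rigidity argument belongs to the circle of ideas of Nishino, Yamaguchi \cite{Yamaguchi}, Maitani--Yamaguchi \cite{MaitaniYamaguchi} and Berndtsson \cite{Berndtsson}. Brunella \cite{Brunella} applied such ideas to the leafwise Poincar\'e metric. We use Bergman norms because they do not see punctures.

\subsection{The Key Deformation Lemma}
We work under two hypotheses:
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item $U$ is affine and $K_X+D$ is big;
\item every entire curve contained in a stratum is Zariski dense in $X$.
\end{enumerate}
In particular, boundary strata contain no entire curves. Fix a closed embedding $P=(P_1,\dots,P_N)\colon U\to\CC^N$. For a nonconstant unit $u\in\OO(U)^*$ put
\[
 \MM=\{f\colon\CC\to U\ \text{holomorphic}:\ u(f(z))=e^{2\pi iz}\},
 \qquad (\tau f)(z)=f(z+1).
\]
We shall see that $\MM$ is compact for locally uniform convergence.

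\begin{lemma}[Key deformation]\label{lem:key}
Assume \textup{(H1)} and \textup{(H2)}, and let $\mu$ be an ergodic $\tau$-invariant probability measure on $\MM$. For $\mu$-almost every $f$ there are $R>0$ and a holomorphic map $\Phi_f\colon\CC\times\{|\zeta|<R\}\to U$ such that
\[
 \Phi_f(\cdot,0)=f,\qquad \Phi_f(\cdot,\zeta)\in\MM\quad(|\zeta|<R).
\]
Moreover, the function $\kappa_f(z)=|\partial_\zeta(P\circ\Phi_f)(z,0)|$ is not identically zero, depends measurably on $f$, and satisfies $\kappa_{\tau f}(z)=\kappa_f(z+1)$.
\end{lemma}

\subsection{Main statements}
A variety is of log general type if a resolution of it has a simple normal crossing compactification with big logarithmic canonical class.

\begin{theorem}[Lang's conjecture for affine threefolds with $b_1>0$]\label{thm:Lang}
Suppose that $U$ is affine and $b_1(U)>0$. If every positive-dimensional closed irreducible subvariety of every stratum is of log general type, then $U$ is Kobayashi hyperbolic and hyperbolically embedded in $X$.
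\end{theorem}

\begin{theorem}[Kobayashi's conjecture for reducible surfaces]\label{thm:Kobayashi}
Let $q\geqslant2$ and let $d_1,\dots,d_q\geqslant1$ satisfy $d_1+\dots+d_q\geqslant7$. For very general surfaces $D_i\subset\PP^3$ of degrees $d_i$, the complement of $D_1+\dots+D_q$ is Kobayashi hyperbolic and hyperbolically embedded in $\PP^3$.
\end{theorem}

The number $7$ cannot be replaced by $6$. For six general planes, the line joining the triple point of the first three to that of the last three meets the divisor in only two points.

\begin{corollary}[Second Main Theorem]\label{cor:SMT}
In the situation of Theorem~\ref{thm:Lang} or Theorem~\ref{thm:Kobayashi}, there is a constant $\mathcal A>0$ such that every entire curve $f\colon\CC\to X$ with $f(\CC)\not\subset D$ satisfies
\[
 T_f(r)\leqslant\mathcal A\,N_f^{[1]}(r,D)\ \|.
\]
\end{corollary}

\subsection{Proof strategy}
The theorem of Guo--Hou--Xie reduces Theorem~\ref{thm:Lang} to (H1) and (H2). If an entire curve exists, we may assume that there is a unit, and then $\MM$ is nonempty. Choose an ergodic measure maximizing the mean of $|P\circ f|^2$ along the real axis. Averaging over a circle in the parameter $\zeta$ of Lemma~\ref{lem:key} strictly increases this mean, which is a contradiction.

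Section~\ref{sec:inputs} collects the notation and the external inputs. Section~\ref{sec:compact} proves that $\MM$ is compact. Section~\ref{sec:differential} constructs a jet differential along the fibers of $u$. Section~\ref{sec:secants} uses secants to lift almost every curve to the whole relative Demailly--Semple tower. Section~\ref{sec:convergence} shows that the resulting formal surface converges with subexponential radius. Section~\ref{sec:main} deduces the main statements from the Key Deformation Lemma, which is proved in Section~\ref{sec:key}. Section~\ref{sec:role} says what remains open.

\section{Logarithmic jets and external inputs}\label{sec:inputs}

\subsection{Nevanlinna functions and Brody's lemma}
Write $z=x+iy$ and $\DD_r=\{|z|<r\}$. The mean of a function $w$ on $|z|=r$ is $m_r(w)=m_r^+(w)+m_r^-(w)$, where the two terms come from the upper and lower semicircles. We normalize $dd^c\log|z|=\delta_0$. Then $dd^c|y|=\pi^{-1}dx$, where $dx$ is length on the real axis.

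Fix a K\"ahler form $\omega$ on $X$, and measure $|f'|$ with it. Put
\[
 T_f(r)=\int_1^r\frac{dt}t\int_{\DD_t}f^*\omega,\qquad
 N_f^{[1]}(r,D)=\int_1^r\#\bigl(\DD_t\cap f^{-1}D\bigr)\frac{dt}t .
\]
An inequality followed by $\|$ may fail on a set of radii of finite measure.

We use Brody's lemma \cite{Brody} in the following form. Let $f_n\colon\DD_{R_n}\to U$ satisfy $R_n|f_n'(0)|\to\infty$. Then there are $a_n\in\DD_{R_n}$ and $0<\rho_n\leqslant|f_n'(0)|^{-1}$ such that a subsequence of $f_n(a_n+\rho_nz)$ converges to an entire curve in $X$ with bounded derivative. By Hurwitz's theorem, a limit of maps into $U$ lies in a single stratum. Hence $U$ is hyperbolically embedded if no stratum contains an entire curve \cite{Green}.

\begin{theorem}[Guo--Hou--Xie {\cite[Theorem~1.2]{GHX1}}]\label{thm:GHX}
Let $S$ be a smooth connected complex projective surface and $B$ a simple normal crossing divisor with $K_S+B$ big. Then all entire curves in $S\setminus B$ lie in a finite union of algebraic curves.
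\end{theorem}

\subsection{The relative Demailly--Semple tower}\label{sub:tower}
We follow \cite{Demailly1997,DethloffLu}. Let $X_0\subset X$ be the open set where $d\log u$ is nonzero as a section of $\Omega_X^1(\log D)$. Let $V_0\subset T_{X_0}(-\log D)$ be its kernel. This bundle has rank two, and $\det V_0^*=\OO(K_X+D)$.

Inductively, let $X_j=\PP(V_{j-1})$ be the bundle of lines, with tautological bundle $\OO_j(-1)$. Let $\TT_j\subset T_{X_j}(-\log D)$ be the kernel of $d\log u$, and let $V_j\subset\TT_j$ be the inverse image of $\OO_j(-1)$. We omit pullbacks from the notation. Then $\TT_0=V_0$ and
\begin{equation}\label{eq:tower}
 T_{X_j/X_{j-1}}=\det V_{j-1}\otimes\OO_j(2),\qquad
 \det V_j=\det V_{j-1}\otimes\OO_j(1)=V_{j-1}/\OO_j(-1).
\end{equation}
Since $\TT_j/V_j=\TT_{j-1}/\OO_j(-1)$, the bundle $\TT_j/V_j$ has a filtration with quotients $\det V_1,\dots,\det V_j$. There are natural maps $\OO_{j+1}(-1)\to\OO_j(-1)$. Such a map vanishes exactly where $\OO_{j+1}(-1)=T_{X_j/X_{j-1}}$.

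\subsection{Functions of linear growth}
We recall two facts of potential theory; see \cite{ArmitageGardiner} for background.

\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Let $\varphi_n$ be differences of subharmonic functions on $\CC$, uniformly bounded above, with $m_1(\varphi_n)$ bounded below. Suppose $dd^c\varphi_n\geqslant-\nu_n$, where the $\nu_n\geqslant0$ have locally uniformly bounded mass. Then a subsequence converges in $L^1_{\mathrm{loc}}$ and in $L^1$ of every segment and circle.

To see this, add the logarithmic potential of $\nu_n$ on a large disc and use compactness of subharmonic functions. The last assertion follows from the Riesz representation, because $a\mapsto\log|\cdot-a|$ is continuous into these $L^1$ spaces.

\item Let $p\geqslant0$ be superharmonic on $\{y>0\}$, and call $a=\inf p/y$ its \emph{slope}. The Riesz--Herglotz representation gives
\[
 \frac1r\int_0^\pi(p-ay)(re^{it})\sin t\,dt\longrightarrow0 .
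\]
Green potentials have slope zero.
\end{enumerate}

Call a measure $\nu\geqslant0$ \emph{admissible} if $\nu(\DD_r)=O(r)$ and $\int|y|(1+|z|^2)^{-1}d\nu<\infty$. Its restriction to either half-plane then has a Green potential $G_\nu\geqslant0$, with $dd^cG_\nu=-\nu$. The \emph{rescalings} of $\nu$ are the measures $r^{-1}\nu(r\,\cdot)$, as $r\to\infty$.

\begin{lemma}[Asymptotic slopes]\label{lem:slopes}
Let $w$ be a difference of subharmonic functions on $\CC$. Suppose $w\leqslant C$ and $dd^cw\geqslant-\nu$ with $\nu$ admissible. Then there are $a_\pm\geqslant0$ such that $w(rz)/r$ converges to the function equal to $-a_\pm|y|$ on $\{\pm y>0\}$. The convergence holds in $L^1_{\mathrm{loc}}$ and in $L^1$ of the unit circle. In particular, the rescalings of $dd^cw$ tend to $-(2\pi)^{-1}(a_++a_-)\,dx$.
\end{lemma}

\begin{proof}
In each half-plane, $G_\nu$ and $C-w+G_\nu$ are nonnegative and superharmonic. So (P2) identifies the limit off the real axis. Jensen's formula gives $m_r(w)\geqslant-O(r)$, and (P1) upgrades the convergence.
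\end{proof}

\begin{lemma}[An interval of nonpositive mass]\label{lem:interval}
Let $h>0$, and let $\varphi\leqslant0$ be a function on $\CC$ such that $\varphi+\pi h|y|$ is subharmonic. If $m_1(\varphi)<-2h$, there is a compact interval $I\subset\RR$ of positive length with
\[
 \varphi<0\ \text{on }I,\qquad dd^c\varphi(I)\leqslant0 .
\]
\end{lemma}

\begin{proof}
If $x_0\in\RR$ and $\varphi(x_0)=0$, the submean inequality gives
\begin{equation}\label{eq:submean}
 m_r\bigl(\varphi(x_0+\cdot)\bigr)\geqslant-2hr\qquad(r>0).
\end{equation}
Thus the open set $O=\{x\in\RR:\varphi(x)<0\}$ contains $0$. Suppose that every compact interval in $O$ has positive mass. Then $\varphi$ is subharmonic on $(\CC\setminus\RR)\cup O$.

If $O=\RR$, then $\varphi$ is constant by Liouville's theorem, and all masses vanish. Otherwise let $x_0$ be an endpoint of a component of $O$. After a reflection, $\varphi$ is subharmonic on a small disc about $x_0$ slit along the radius to the right, and is negative there. So $\varphi(x_0+\zeta^2)$ is negative and subharmonic on an upper half-disc. Comparison with harmonic measure bounds it by $-c\operatorname{Im}\zeta$ near $0$, with $c>0$. The left side of \eqref{eq:submean} is then at most $-c'\sqrt r$ for small $r$, a contradiction.
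\end{proof}

\subsection{Variation of Bergman norms}
Let $\mathcal S$ be a Stein surface with a holomorphic submersion $z\colon\mathcal S\to\CC$, and let $\phi$ be plurisubharmonic on $\mathcal S$. Let $H_z$ be the Hilbert space of holomorphic $1$-forms on the fiber $\mathcal S_z$ with $\|\alpha\|^2=\int|\alpha|^2e^{-\phi}<\infty$. We use the optimal $L^2$ extension theorem of B{\l}ocki and Guan--Zhou \cite{Blocki,GuanZhou}. For a disc $\Delta$ centred at $z_0$, it extends each $\alpha\in H_{z_0}$ to a holomorphic relative form $(\alpha_z)_{z\in\Delta}$ such that the mean of $\|\alpha_z\|^2$ over $\Delta$ is at most $\|\alpha\|^2$.

Let $(z,s)$ be local coordinates on $\mathcal S$. A \emph{jet functional} $\xi_z\in H_z^*$ is a finite linear combination, with coefficients holomorphic in $z$, of the Taylor coefficients of $\alpha/ds$ at $s=0$.

\begin{lemma}[Subharmonicity and rigidity]\label{lem:Bergman}
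For a jet functional $\xi$, the function $\log\|\xi_z\|$ is subharmonic or identically $-\infty$. Suppose $\|\xi_z\|\equiv1$, and let $\alpha_z$ be the unit vector with $\xi_z(\alpha_z)=1$. Then every Taylor coefficient of $\alpha_z$ is holomorphic in $z$.
\end{lemma}

\begin{proof}
Montel's theorem and Fatou's lemma show that $\|\xi_z\|$ is locally bounded and upper semicontinuous. Take the optimal extension $(\alpha_z)$ of a unit vector of $H_{z_0}$. Apply the submean inequality to $\log|\xi_z(\alpha_z)|$ and use the concavity of the logarithm. This gives the submean inequality for $\log\|\xi_z\|$.

For the second assertion, let $\eta$ be a jet functional and $g$ a holomorphic function. Locally uniformly,
\[
 \log\|\xi_z+\varepsilon g\eta_z\|
 =\varepsilon\operatorname{Re}\bigl(g\,\eta_z(\alpha_z)\bigr)+O(\varepsilon^2).
\]
So $\operatorname{Re}(g\,\eta_z(\alpha_z))$ is subharmonic for every $g$, hence harmonic. Both $\eta_z(\alpha_z)$ and $z\,\eta_z(\alpha_z)$ are therefore harmonic, which forces $\eta_z(\alpha_z)$ to be holomorphic.
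\end{proof}

\section{The compact space of normalized curves}\label{sec:compact}

\begin{proposition}\label{prop:compact}
Assume \textup{(H2)}, and let $u$ be a nonconstant unit.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $U$ contains an entire curve, then $\MM\neq\varnothing$.
\item There is a constant $C$ with $|f'(z)|\leqslant C/(1+|y|)$ for all $f\in\MM$.
\item The space $\MM$ is compact, and $\tau$ has no periodic point.
\item All curves of $\MM$ lie in one compact subset of $X_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (H2), every entire curve that is a limit of maps into $U$ lies in $U$, and $u$ is nonconstant on it.

(i) Brody's lemma gives an entire curve $g$ in $U$ with bounded derivative. Since $T_g(r)=O(r^2)$, we have $u\circ g=e^h$ for a polynomial $h$ of degree one or two. Suppose the degree is two. Then $T_g(r)\geqslant cr^2$ for large $r$, so $|g'(z_n)|\geqslant c'>0$ along some sequence $z_n\to\infty$. A subsequence of $g(z_n+\cdot)$ converges to an entire curve in $U$. Along it $h'(z_n)$ stays bounded, which is absurd. So $h$ is affine, and a change of variable puts $g$ in $\MM$.

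(ii) If the derivatives were unbounded on $\MM$, Brody's lemma would apply with $\rho_n\to0$, and $u$ would be constant on the limit. So they are bounded. Next, there are a compact set $U_0\subset U$ and a constant $C$ with
\begin{equation}\label{eq:thick}
 |f'(z)|\,\dist\bigl(z,f^{-1}U_0\bigr)\leqslant C\qquad(f\in\MM).
\end{equation}
Otherwise Brody's lemma, applied along an exhaustion of $U$, would give an entire limit meeting $D$. In particular $f^{-1}U_0\neq\varnothing$. Since $\log|u|$ is bounded on $U_0$, the sets $f^{-1}U_0$ lie in a fixed horizontal strip. This proves (ii).

(iii) Let $E_f\subset\RR$ be the projection of $f^{-1}U_0$. It is closed and nonempty. We claim that the gaps of the sets $E_f$ have bounded length. If not, translate by integers so that longer and longer gaps have an endpoint in $[0,1]$, and pass to a limit $f$. This limit meets $U_0$, so it belongs to $\MM$. By \eqref{eq:thick},
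\[
 |f'(z)|\leqslant C/\bigl(1+\dist(z,J)\bigr)
\]
for one of the two real half-axes $J$. Hence the rescalings of $f^*\omega$ tend to zero off $J$.

Let $s_D$ be the canonical section of $\OO(D)$ and put $w=\log\|s_D\circ f\|$. Then $|dd^cw|\leqslant Cf^*\omega$, and $f^*\omega$ is admissible by (ii). Since $u$ and $u^{-1}$ have poles only on $D$, we have $w\leqslant C-c|y|$ with $c>0$. By Lemma~\ref{lem:slopes}, the rescalings of $dd^cw$ tend to a nonzero multiple of $dx$ on the whole axis. This contradiction proves the claim.

It follows that every limit of elements of $\MM$ meets $U_0$ and so belongs to $\MM$. Thus $\MM$ is compact. A periodic point would descend to a map of finite area on $\CC^*$. That map would extend to $\PP^1$, contrary to (H2).

(iv) Each $f\in\MM$ lies in $X_0$, because $f^*d\log u=2\pi i\,dz$. Consider a limit of points $f_n(z_n)$. If $\operatorname{Im}z_n$ is bounded, the limit lies on a curve of $\MM$ by (iii). Otherwise it lies on the divisor of $u$, where $d\log u$ has a nonzero residue.
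\end{proof}

\section{The first negatively twisted differential}\label{sec:differential}

The next statement is a case of Demailly's existence theorem \cite{Demailly2011}; see also the algebraic treatment of Cadorel \cite{Cadorel}. We include a proof because we impose no condition along $X\setminus X_0$, which may be very singular.

\begin{proposition}\label{prop:differential}
Suppose that $K_X+D$ is big, and let $A$ be ample on $X$. For some $k\geqslant1$ and $m\geqslant0$, the bundle $\OO_k(m)\otimes A^{-1}$ has a nonzero regular section on $X_k$.
\end{proposition}

\begin{proof}
Choose a smooth projective modification $\widetilde X\to X$, isomorphic over $X_0$, on which $V_0$ extends to a vector bundle and $\widetilde X\setminus X_0$ is a divisor. Twist the extension down by a large multiple of that divisor. We obtain a bundle $V$ with a map $V\to T_{\widetilde X}$ and with $\det V^*$ big.

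Let $E_{k,m}$ be the bundle of Green--Griffiths differentials along $V$. For a local frame $\theta_1,\theta_2$ of $V^*$, its sections are the polynomials of weight $m$ in symbols $\theta_i^{(j-1)}$ of weight $j$, for $1\leqslant j\leqslant k$. Frames are changed by the Leibniz rule, with $g'=dg|_V$ for a function $g$.

Pull back to a further smooth modification on which $V^*$ is an extension of line bundles $L_1,L_2$. There $E_{k,m}$ is filtered by line bundles, one for each monomial. The monomial with exponents $l_{ij}$ gives $n_1L_1+n_2L_2$, where $n_i=\sum_jl_{ij}$.

Write $L_1+L_2\sim_{\mathbb Q}2A'+B$ with $A'$ ample and $B$ effective. Put $h_k=\sum_{j\leqslant k}1/j$, and let $M$ be a sufficiently divisible integer with $M\sim mh_k/(2k)$ as $m\to\infty$. After twisting by $-M(A'+B)$, the graded pieces are
\[
 M(A'+a_1L_1+a_2L_2),\qquad a_i=n_i/M-1 .
\]
For large $M$, each of them satisfies
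\begin{equation}\label{eq:h0h1}
 h^0-h^1\geqslant M^3\bigl(c-C|a_1|^3-C|a_2|^3\bigr),
\end{equation}
with $c,C>0$ independent of $k$. For small $a_i$ this follows from Kodaira vanishing and Riemann--Roch. Otherwise it follows from the cubic growth bound for cohomology.

As $m\to\infty$, the points $(jl_{ij}/m)$ equidistribute on the standard simplex with $2k$ vertices. Let $e_{ij}$ be independent exponential random variables of mean one. The limiting law of $1+a_i$ is that of
\[
 \frac{\sum_je_{ij}/j}{h_k}\cdot\frac{2k}{\sum_{i',j}e_{i'j}} .
\]
Both factors tend to $1$ in $L^6$ as $k\to\infty$. So the average of the right side of \eqref{eq:h0h1} is positive for $m\gg k\gg1$. Since $h^0-h^1$ is superadditive in exact sequences, $E_{k,m}\otimes\OO(-M(A'+B))$ has a nonzero section. This gives a nonzero section of $E_{k,m}\otimes A^{-1}$ on $X_0$.

The unipotent group of reparametrizations tangent to the identity acts on the finite-dimensional span of the orbit of this section. It fixes a nonzero vector. A nonzero homogeneous component of that vector is an invariant jet differential, of some weight $m'\geqslant0$. By the direct image formula \cite{Demailly1997,DethloffLu}, it is a section of $\OO_k(m')\otimes A^{-1}$.
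\end{proof}

\section{Secants and lifts to the relative tower}\label{sec:secants}

In Sections~\ref{sec:secants}, \ref{sec:convergence} and \ref{sec:key} we assume (H1) and (H2) and fix an ergodic measure $\mu$ on $\MM$. It has no atoms, by Proposition~\ref{prop:compact}(iii). Probability measures are taken complete.

\subsection{Stationary curves and their degrees}
Consider functions, maps or measures on $\CC$ that depend measurably on a point of $(\MM,\mu)$, or of an ergodic extension of it. We call such an object \emph{stationary} if applying $\tau$ to the point has the same effect as the translation $z\mapsto z+1$. The \emph{intensity} $\overline\nu$ of a stationary measure $\nu$ is the expected mass of the strip $\{0\leqslant x<1\}$. For $\nu\geqslant0$, Birkhoff's theorem gives almost surely
\begin{equation}\label{eq:Birkhoff}
 \frac1r\int_1^r\nu(\DD_t)\frac{dt}t\longrightarrow2\overline\nu\in[0,\infty].
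\end{equation}
If $\overline\nu<\infty$, the rescalings of $\nu$ tend to $\overline\nu\,dx$. Moreover $\nu$ is then almost surely admissible, because $\sum_{n\in\mathbb Z}|y|/(1+|z+n|^2)$ is bounded.

A \emph{stationary curve} is a stationary holomorphic map $\gamma$ into a fixed compact subset of a quasi-projective manifold, whose area measure has finite intensity. For a line bundle $L$, let $\deg L$ be the intensity of $\gamma^*c_1(L)$. Rescaling shows that it does not depend on the metric.

Let $s$ be a regular section of $L$ with $s\circ\gamma\not\equiv0$. Lemma~\ref{lem:slopes} applies to $\log\|s\circ\gamma\|$. Denote the numbers $a_\pm$ by $v_\pm(s)$; they are almost surely constant. The Poincar\'e--Lelong formula gives
\begin{equation}\label{eq:degree}
 \deg L=\overline{\dv(s\circ\gamma)}+\frac{v_+(s)+v_-(s)}{2\pi}\geqslant0 .
\end{equation}
The Zariski closure of a stationary curve is almost surely constant, since each graded piece of its ideal is a $\tau$-invariant measurable function.

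The curve $\gamma_0=f$ is stationary and Zariski dense. Write a multiple of $K_X+D$ as an ample divisor plus an effective one. Then \eqref{eq:degree} gives
\begin{equation}\label{eq:negative}
 \deg\det V_0<0 .
\end{equation}

\subsection{A tautological inequality for secants}

\begin{proposition}\label{prop:secant}
Let $\gamma_f\colon\CC\to X_j$ be a stationary curve lifting $f$, with Zariski closure $Z$. On an ergodic extension of $(\MM,\mu)$ there is a stationary curve in $\PP(\TT_j)$ lifting $\gamma_f$, whose tautological line bundle $\ell\subset\gamma_f^*\TT_j$ is tangent to $Z$ and has $\deg\ell\geqslant0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the logarithmic diagonal.}
Let $Y$ be a projective compactification of $X_j$ over $X$, and let $s_i$ be the canonical section of $\OO(D_i)$. Over $Y\times Y$ form the fiber product of the bundles
\[
 \PP\bigl(p_1^*\OO(D_i)\oplus p_2^*\OO(D_i)\bigr).
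\]
Let $W$ be the closure in it of the part of $Y\times Y$ over $U\times U$, embedded by the ratios $[p_1^*s_i:p_2^*s_i]$. Let $\Delta\subset W$ be the closure of the diagonal.

Over $X_j$, local coordinates on $W$ near $\Delta$ are the coordinates of the first point, the ratios of corresponding boundary coordinates, and the differences of the other coordinates. So $\Delta$ has normal bundle $T_{X_j}(-\log D)$ there. Blow up $\Delta$, obtaining $\widetilde W$ with exceptional divisor $E$. Over $X_j$ we have $E=\PP(T_{X_j}(-\log D))$, and $\OO(E)|_E$ is the tautological subbundle.

Choose $H$ ample on $W$ with $H-E$ ample on $\widetilde W$. Give both Fubini--Study metrics, with curvatures $\omega_H$ and $\omega_{H-E}$. Normalize the canonical section $s_E$ so that $\|s_E\|\leqslant1$ for the quotient metric.

A pair $f\neq g$ in $\MM$ defines a curve $\Gamma=(\gamma_f,\gamma_g)$ in $\widetilde W$. The function $w=\log\|s_E\circ\Gamma\|$ satisfies
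\begin{equation}\label{eq:pair}
 w\leqslant0,\qquad dd^cw+\Gamma^*\omega_H\geqslant\Gamma^*\omega_{H-E}\geqslant0 .
\end{equation}

We may take $H$ to be a combination of pullbacks from the two factors and the relative hyperplane bundles. Up to $dd^c$ of a bounded function, $\Gamma^*\omega_H$ is then a fixed combination of the area forms of $\gamma_f$ and $\gamma_g$ and of the measures
\[
 dd^c\max\bigl(\log\|s_i\circ f\|,\ \log\|s_i\circ g\|\bigr).
\]
The rescaled limits of the two area forms, and of the functions inside each maximum, are the same for almost all $f$ and $g$. By Egorov's theorem the convergence is uniform on a set $\mathcal G$ of positive measure. Hence the rescalings of $\Gamma^*\omega_H$ tend to $h\,dx$, uniformly for $f,g\in\mathcal G$. The case $f=g$, viewed in $W$, shows that $h$ is the degree of $H|_\Delta$ on $\gamma_f$. We may also assume that the orbit of $(f,\gamma_f)$ equidistributes, forward and backward, for each $f\in\mathcal G$.

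\emph{Step 2: choice of a scale.}
The set $\mathcal G$ is uncountable. So it contains $f$ and a sequence $g_n\neq f$ with $\gamma_{g_n}\to\gamma_f$ locally uniformly. Let $\Gamma_n$ and $w_n$ correspond to $(f,g_n)$. For fixed $r$ we have $m_r(w_n)\to-\infty$. For fixed $n$, Jensen's formula and \eqref{eq:pair} give $\liminf_r m_r(w_n)/r\geqslant-2h$. We can therefore choose $r_n\to\infty$ with
\[
 m_{r_n}(w_n)=-(2h+1)r_n .
\]
By (P1), a subsequence of $w_n(r_nz)/r_n$ converges to a function $\varphi$ as in Lemma~\ref{lem:interval}. Let $I$ be the interval given by that lemma.

Convergence in $L^1(I)$ and the inequality $\varphi<0$ on $I$ give
\begin{equation}\label{eq:close}
 \frac1{r_n}\int_{r_nI}\|s_E\circ\Gamma_n\|\,dx\longrightarrow0 .
\end{equation}
The positive measures $dd^cw_n+\Gamma_n^*\omega_H$, rescaled by $r_n$, converge to $dd^c\varphi+h\,dx$. This limit has mass at most $h|I|$ on the compact set $I$. So for every fixed $b>0$,
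\begin{equation}\label{eq:area}
 \limsup_n\frac1{r_n|I|}\int_{\dist(z,r_nI)\leqslant b}\Gamma_n^*\omega_{H-E}\leqslant h .
\end{equation}

\emph{Step 3: averaging.}
Give the holomorphic maps $\CC\to\widetilde W$ the topology of local convergence in measure. A sequence with locally bounded area has a subsequence converging to a holomorphic map, locally uniformly off a discrete set. So area bounds on all the discs $\DD_k$ define compact sets, and the area of an open set is lower semicontinuous.

Consider the uniform probability measure on the points
\[
 \bigl(\tau^kf,\ \Gamma_n(\cdot+k)\bigr),\qquad k\in\mathbb Z\cap r_nI .
\]
These measures are tight by \eqref{eq:area}. A limit is a shift-invariant law on pairs $(f,\Gamma)$, where $f$ has law $\mu$ and $p_1\circ\Gamma=\gamma_f$. Under this law, $\Gamma^*\omega_{H-E}$ has intensity at most $h$.

The bounded function $\Gamma\mapsto\int_0^1\|s_E\circ\Gamma\|\,dx$ is continuous on the compact sets above. Its mean is zero by \eqref{eq:close}. So $\Gamma$ lies in $E$ almost surely, and defines a line subbundle $\ell$. Pass to an ergodic component that projects to $\mu$ and still has $\deg(H-E)\leqslant h$. Then $\deg\ell=\deg\OO(E)\geqslant0$.

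Finally, let $F$ be either $u$ or a local regular function vanishing on $Z$. Divide $p_1^*F-p_2^*F$ by a local equation of $E$. The quotient vanishes on every $\Gamma_n$, and it restricts to $dF$ on $E$. Hence $dF(\ell)=0$. Thus $\ell$ lies in $\TT_j$ and is tangent to $Z$.
\end{proof}

\subsection{Lifts of every order}

\begin{proposition}\label{prop:lifts}
On $(\MM,\mu)$ there are stationary curves $\gamma_j\colon\CC\to X_j$, each lifting the previous one, with $\gamma_0=f$. Let $Z_j$ be the Zariski closure of $\gamma_j$, and put $\ell_j=\gamma_j^*\OO_j(-1)$ and $e_j=\deg\OO_j(1)$. Then $\ell_{j+1}$ is tangent to $Z_j$, the maps $\ell_{j+1}\to\ell_j$ are nonzero, and
\[
 e_1\leqslant e_2\leqslant\cdots\leqslant0 .
\]
\end{proposition}

\begin{proof}
Suppose that $\gamma_0,\dots,\gamma_j$ have been constructed with $e_i\leqslant0$. By \eqref{eq:tower} and \eqref{eq:negative}, the bundles $\det V_i$ for $i\leqslant j$ have negative degree. So does $T_{X_j/X_{j-1}}$ when $j\geqslant1$. Let $\ell$ be given by Proposition~\ref{prop:secant}. Applying \eqref{eq:degree} to the successive quotients of $\TT_j/V_j$ shows that $\ell\subset V_j$.

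Take two copies $\ell,\ell'$ that are conditionally independent given $f$. On almost every ergodic component, the wedge map $\ell\otimes\ell'\to\det V_j$ vanishes by \eqref{eq:degree}. So $\ell=\ell'$, which means that $\ell$ is a function of $f$. It defines $\gamma_{j+1}$, with $e_{j+1}\leqslant0$.

For $j\geqslant1$, the line $\ell$ cannot be $T_{X_j/X_{j-1}}$, because the latter has negative degree. Hence $\ell_{j+1}\to\ell_j$ is nonzero, and \eqref{eq:degree} gives $e_j\leqslant e_{j+1}$.
\end{proof}

\section{Convergence of the formal surface}\label{sec:convergence}

\subsection{The differential field}
Put $\varepsilon_j=\lim_ke_k-e_j$. Then $\varepsilon_j\to0$ and $e_j+\varepsilon_j\leqslant0$. Apply \eqref{eq:degree} to the maps $\ell_k\to\ell_j$ for $k\geqslant j$. Their zero divisors increase with $k$ to a stationary divisor $\ZZ_j$, and
\begin{equation}\label{eq:defect}
 \overline{\ZZ_j}\leqslant\varepsilon_j,\qquad
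 v_\pm(\ell_k\to\ell_j)\leqslant2\pi\varepsilon_j .
\end{equation}
In particular $\ZZ_j$ is locally finite. From now on $\ell$ denotes the line bundle $\ell_j(-\ZZ_j)$ on $\CC$. It is independent of $j$, and near any given point it equals $\ell_j$ for all large $j$.

Let $\KK=\bigcup_j\CC(Z_j)$. For almost every $f$, this is a field of meromorphic functions on $\CC$. Since $\ell_{j+1}$ is tangent to $Z_j$, the restriction $dg|_\ell$ is well defined for $g\in\KK$. Every rational $1$-form $\theta$ with $\theta|_\ell\neq0$ therefore gives a derivation
\[
 \partial_\theta\colon\KK\to\KK,\qquad \partial_\theta g=\frac{dg|_\ell}{\theta|_\ell},\qquad \partial_\theta u=0 .
\]
We also regard $\partial_\theta$ as the meromorphic section of $\ell$ dual to $\theta$.

Order the coordinates so that $dP_1|_\ell\neq0$, and write $\partial=\partial_{dP_1}$. The field $\CC(Z_{j+1})$ is generated by $\CC(Z_j)$ and its image under $\partial$.

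\begin{lemma}\label{lem:fg}
The field $\KK$ is finitely generated over $\CC$.
\end{lemma}

\begin{proof}
Complete $u,P_1$ to a transcendence basis $u,P_1,g$ of $\CC(X)=\CC(Z_0)$. Then $\CC(Z_j)=\CC(X)(\partial g,\dots,\partial^jg)$. The bundle in Proposition~\ref{prop:differential} has negative degree, so its section vanishes on $Z_k$. Thus $\dim Z_k<3+k$, and some $\partial^jg$ with $j\geqslant1$ is algebraic over $\CC(Z_{j-1})$. Differentiating its minimal polynomial gives $\partial^{j+1}g\in\CC(Z_j)$. Hence $\KK=\CC(Z_j)$.
\end{proof}

The numbers $v_\pm$ extend to valuations of $\KK$: the rescalings of $\log|g|$ tend to $-v_\pm(g)|y|$ on the two half-planes. Their centres on $X$ lie in $X_0$, by Proposition~\ref{prop:compact}(iv). So they have centres on every $X_j$. For a section $s$ of a line bundle, $v_\pm(s)$ is the valuation of $s$ in a frame at the centre. One checks this for a globally generated bundle with its induced metric, and takes quotients.

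\subsection{Parameters and pole orders}
The bundle $\Omega^1_{X_{j-1}}(\log D)$ is locally generated by forms $d\log\chi$, where $\chi$ is a local unit or a local equation of a component of $D$. For each $j$, fix finitely many such generators on a finite open cover. A \emph{parameter of level $j$} is one of these forms $\theta=d\log\chi$ that is defined at the generic point of $Z_{j-1}$ and has $\theta|_{\ell_j}\neq0$. Put
\begin{equation}\label{eq:series}
 \Phi_\theta(z,s)=\sum_{k\geqslant0}c_k(z)s^k,\qquad c_k=\frac{\partial_\theta^kP}{k!}.
\end{equation}
Taylor expansion is a ring homomorphism $\KK\to\KK[[s]]$. So, wherever it converges, $\Phi_\theta$ takes values in $U\subset\CC^N$ and satisfies $u\circ\Phi_\theta=e^{2\pi iz}$. The expansion of $\chi$ is $\chi(z)e^s$.

Let $\rho_\theta(z)$ be the supremum of the $\rho\leqslant1$ such that \eqref{eq:series} converges uniformly on the product of a neighborhood of $z$ with $\{|s|\leqslant\rho\}$. We put $\rho_\theta(z)=0$ if there is no such $\rho$.

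\begin{lemma}\label{lem:poles}
Let $v$ be $v_+$, $v_-$ or $\ord_{z_0}$, and let $\theta$ be a parameter of level $j$. Near the centre of $v$ on $X_{j-1}$, write $\theta=\theta_0/b$ with $\theta_0$ a regular logarithmic form and $b$ a regular function. Then for $k\geqslant1$,
\[
 v(\partial_\theta^kP_i)\geqslant-(2k-1)\,v\bigl(\theta_0|_{\ell_{j+k-1}}\bigr)-n_0\,v(s_D),
\]
where $n_0$ bounds the pole orders of the $P_i$ along $D$.
\end{lemma}

\begin{proof}
Put $m=j+k-1$. Near the centre on $X_m$, choose a section $\xi$ of $V_m$ that projects to a generator of $\OO_m(-1)$. Its projection to each lower level lies in the tautological line. Hence $\partial_\theta^kP_i$ is the restriction to $Z_m$ of
\[
 \Bigl(\frac{b\,\xi}{\theta_0(\xi)}\Bigr)^kP_i .
\]
The logarithmic field $\xi$ preserves $\OO(n_0D)$. By induction on $k$, the product of this expression with $\theta_0(\xi)^{2k-1}$ is a section of $\OO(n_0D)$.
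\end{proof}

\begin{proposition}[Subexponential radius]\label{prop:radius}
For almost every $f$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $z_0$ there is a parameter $\theta$ such that $\partial_\theta$ is a frame of $\ell$ near $z_0$ and $\rho_\theta(z_0)>0$.
\item For every $j$ there are parameters $\theta_\pm$ of level $j$ with
\[
 v_\pm(\theta_\pm|_{\ell_j})=0,\qquad
 \limsup_{r\to\infty}\frac1r\,m_r^\pm\Bigl(\log\frac1{\rho_{\theta_\pm}}\Bigr)\leqslant4\varepsilon_j .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a crude bound, valid for any parameter. Choose finitely many generators of $\KK$ that include the $P_i$, and invert a common denominator of their derivatives. This gives an algebra $\CC[g_1,\dots,g_a]$ stable under $\partial_\theta$. The $g_i$ satisfy a polynomial differential system, so Cauchy's existence theorem gives
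\begin{equation}\label{eq:Cauchy}
 |c_k|\leqslant M^k\quad(k\geqslant1),\qquad M=C\bigl(1+\max|g_i|\bigr)^{n_1}.
\end{equation}
Write each $g_i$ as a quotient of sections. Then $\log M\leqslant-w$, where $w$ is a constant plus the logarithm of the norm of a nonzero section. Thus $w$ satisfies the hypotheses of Lemma~\ref{lem:slopes} with a smooth $\nu$.

(i) Choose $j$ with $\ell=\ell_j$ near $z_0$, and a parameter that generates $\OO_j(1)$ at $\gamma_j(z_0)$. By Lemma~\ref{lem:poles}, all the $c_k$ are holomorphic on one disc about $z_0$. Apply \eqref{eq:Cauchy} on a small circle avoiding the poles of the $g_i$, and use the maximum principle.

(ii) We treat the upper half-plane. Choose a parameter $\theta=d\log\chi$ that generates $\OO_j(1)$ at the centre of $v_+$. Lemma~\ref{lem:poles} and \eqref{eq:defect} give
\begin{equation}\label{eq:type}
 v_+(c_k)\geqslant-4\pi\varepsilon_jk-C,
\end{equation}
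where $v_+(c_k)$ is the minimum over the coordinates.

To control poles at finite points, write $\chi=s_1/s_2$ as a quotient of sections not vanishing on $Z_{j-1}$. Take $\theta_0=s_2\,ds_1-s_1\,ds_2$ and $b=s_1s_2$ in Lemma~\ref{lem:poles}. The poles of $c_k$ are then bounded by $2k\ZZ$, where $\ZZ=\dv(\theta_0|_{\ell_j})+\ZZ_j$. This divisor has finite intensity, so it is admissible.

Let $a$ be the slope of the nonnegative superharmonic function $G_\nu-w$. Put
\[
 p=G_\nu-w-ay+2G_\ZZ .
\]
This function is nonnegative and superharmonic, has slope zero, and is continuous off a discrete set. It does not depend on $k$. For $c_k\not\equiv0$, the function
\[
 p+ay-\frac1k\log|c_k|
\]
is superharmonic. It is nonnegative by \eqref{eq:Cauchy}, and its slope is $a+v_+(c_k)/k$. By definition, such a function dominates its slope times $y$. With \eqref{eq:type} this yields
\[
 \frac1k\log|c_k|\leqslant p+\Bigl(4\pi\varepsilon_j+\frac Ck\Bigr)y .
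\]
Hence, off a discrete set,
\[
 \log\frac1{\rho_\theta}\leqslant\min\{\,p+4\pi\varepsilon_jy,\ -w\,\}.
\]
By (P2), $p(re^{it})/r$ tends to zero in measure on $(0,\pi)$. By Lemma~\ref{lem:slopes}, the functions $w(re^{it})/r$ are uniformly integrable. Since $m_r^+(y)=r/\pi$, the estimate follows.
\end{proof}

\section{Proofs of the main statements}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:Lang}]
Hypothesis (H1) holds because $U$ is itself of log general type. Suppose that an entire curve in a stratum had Zariski closure of dimension one or two. It would lift to a resolution of that closure, contrary to Picard's theorem or to Theorem~\ref{thm:GHX}. So (H2) holds. It remains to exclude entire curves in $U$. Suppose there is one.

Assume first that $b_1(X)>0$. Take an entire curve $g$ in $U$ with bounded derivative. It is Zariski dense, so it has nonconstant image in the Albanese variety. Hence $g^*\eta\neq0$ for some holomorphic $1$-form $\eta$ on $X$. By Liouville's theorem $g^*\eta$ is a constant multiple of $dz$, so $|g'|$ is bounded below. Every limit of translates of $g$ is then nonconstant and lies in $U$. Thus $g(\CC)$ is relatively compact in the affine variety $U$, which is absurd.

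So $b_1(X)=0$. Since $b_1(U)>0$, the Gysin sequence gives a nontrivial relation among the classes of the $D_i$. As $\operatorname{Pic}^0(X)=0$, this gives a nonconstant unit $u$. By Proposition~\ref{prop:compact}, the space $\MM$ is nonempty and compact. Put
\[
 \psi(f)=\int_0^1|P(f(x))|^2dx .
\]
Let $\beta$ be the maximum of $\int\psi\,d\mu$ over all invariant probability measures. It is attained at an ergodic measure $\mu$. Limits of empirical measures are invariant, so
\begin{equation}\label{eq:max}
 \limsup_{n\to\infty}\frac1n\int_0^n|P(g(x))|^2dx\leqslant\beta
 \qquad\text{for every }g\in\MM .
\end{equation}

Take a $\mu$-typical $f$, the family $\Phi_f$ of Lemma~\ref{lem:key}, and $0<\rho<R$. Parseval's formula gives
\[
 \frac1{2\pi}\int_0^{2\pi}\bigl|P(\Phi_f(x,\rho e^{it}))\bigr|^2dt
 \geqslant|P(f(x))|^2+\rho^2\kappa_f(x)^2 .
\]
Average over $0\leqslant x\leqslant n$ and let $n\to\infty$. The integrand on the left is uniformly bounded, so Fatou's lemma and \eqref{eq:max} apply. On the right we use Birkhoff's theorem. We obtain
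\[
 \beta\geqslant\beta+\rho^2\int_\MM\int_0^1\kappa_g(x)^2\,dx\,d\mu(g)>\beta .
\]
This contradiction shows that no stratum contains an entire curve.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Kobayashi}]
The complement is affine, with $b_1=q-1>0$. We check the hypothesis of Theorem~\ref{thm:Lang} by the method of \cite{Ein,PacienzaRousseau}. Put $d=\sum d_i$. Let $B\subset\prod H^0(\OO(d_i))$ be the open set of tuples with simple normal crossings, and let $\mathcal D\subset\PP^3\times B$ be the universal divisor.

At $b=(F_i)$, let $\mathcal K$ be the kernel of
\[
 \OO(1)^4\oplus\bigoplus_iH^0(\OO(d_i))\otimes\OO\longrightarrow\bigoplus_i\OO(d_i),
 \qquad(v,(G_i))\longmapsto\bigl(dF_i(v)+G_i\bigr)_i .
\]
It is an extension of $\OO(1)^4$ by the sum of the kernels $M_{d_i}$ of the evaluation maps. Each $M_{d_i}(1)$ is globally generated and has $H^1=0$. So $\mathcal K(1)$ is globally generated. Together with the fields that rescale the $F_i$, the bundle $\mathcal K$ generates $T_{\PP^3\times B}(-\log\mathcal D)|_b$.

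Let $T$ be the logarithmic tangent bundle of the closure of a universal stratum, restricted to the fiber over $b$. It is a quotient of the restriction of the preceding bundle. So $T(1)$ is globally generated, and $\det T^*=\OO(d-4)$.

Suppose now that the coefficients of $b$ are algebraically independent over $\mathbb Q$. Let $Y$ be a positive-dimensional subvariety of a stratum, of codimension $c\leqslant2$ in it. Let $(\widetilde Y,\partial\widetilde Y)$ be a logarithmic resolution of its closure. Spread these out and cut down the base. We obtain a logarithmically smooth family over a base \'etale over $B$, with fiber $\widetilde Y$. It maps to the universal stratum, immersively at a general point of $\widetilde Y$. Pulling back logarithmic forms gives a generically surjective map
\[
 \textstyle\bigwedge^cT\otimes\OO(d-4)\big|_{\widetilde Y}\longrightarrow\OO\bigl(K_{\widetilde Y}+\partial\widetilde Y\bigr).
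\]
Since $\bigwedge^cT\otimes\OO(c)$ is globally generated, the target has a nonzero section after twisting by $\OO(-(d-4-c))$. As $d-4-c\geqslant1$, the variety $Y$ is of log general type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SMT}]
Since $U$ contains no entire curve, the discrete set $f^{-1}D$ has at least two points. Let $\lambda|dz|$ be the complete metric of curvature $-1$ on its complement, and put $\nu=\lambda^2dx\,dy/(2\pi)$. Hyperbolic embedding gives $f^*\omega\leqslant C\nu$, with $C$ independent of $f$.

Put $S(r)=\int_1^r\nu(\DD_t)\,dt/t$. We have $dd^c\log\lambda=\nu-\sum_{a\in f^{-1}D}\delta_a$, so
\[
 S(r)=N_f^{[1]}(r,D)+m_r(\log\lambda)+O(1).
\]
Concavity of the logarithm and Borel's growth lemma give
\[
 m_r(\log\lambda)\leqslant\tfrac12\log\bigl(r^{-1}(rS')'\bigr)\leqslant\tfrac12\log r+2\log S(r)\ \|.
\]
Since $N_f^{[1]}(r,D)\geqslant2\log r-O(1)$, it follows that $S(r)\leqslant2N_f^{[1]}(r,D)\ \|$. Take $\mathcal A=2C$.
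\end{proof}

\section{Proof of the key deformation lemma}\label{sec:key}

The series \eqref{eq:series} describe one surface in different fiber coordinates. We look for a coordinate that is canonical up to a rotation and depends holomorphically on $z$. Two complementary constructions provide it, according to whether or not the fibers of the surface carry square-integrable holomorphic forms.

\subsection{The domain of existence}
Fix a typical $f$, and let $\EE\subset\CC$ be the discrete zero set of $dP_1|_\ell$. For $z\notin\EE$, Proposition~\ref{prop:radius}(i) allows us to use $P_1$ as the fiber coordinate. This gives germs of a $\CC^N$-valued function $\Psi(z,P_1)$, which are analytic continuations of one another. Let $\cR$ be their domain of existence. It is an unramified Riemann domain over $\CC^2$, and it is Stein by Oka's theorem \cite[Section~5.4]{Hormander}.

The initial germs form a section $\sigma\colon\CC\setminus\EE\to\cR$. Let $\cR_z^0$ be the component of the fiber over $z$ that contains $\sigma(z)$. Its tangent line at $\sigma(z)$ is $\ell_z$.

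\begin{lemma}[Embedded discs]\label{lem:discs}
Let $\theta$ be a parameter. For $z$ outside a discrete set, $\Phi_\theta(z,\cdot)$ induces an injective holomorphic map from the disc $\{|s|<\rho_\theta(z)\}$, minus a discrete subset, into $\cR_z^0$. It sends $0$ to $\sigma(z)$.
\end{lemma}

\begin{proof}
Remove the critical points of the first coordinate of $\Phi_\theta(z,\cdot)$. At every other point, $\Phi_\theta$ defines a continuation of $\Psi$. This gives the map.

Write $\theta=d\log\chi$. As an element of $\KK$, the function $\chi$ is a rational expression in finitely many $\partial^kP_i$. Exclude the $z$ where this expression or $\chi^{-1}$ is undefined. Then $\chi(z)e^s$ is determined by the germ of $\Psi$ at the image of $s$. Since $|s|<1$, the map is injective.
\end{proof}

All objects constructed below are determined by the Taylor coefficients of $\Psi$, so they commute with $\tau$. They are also measurable in $f$. Indeed, continuation along polygonal paths and $L^2$ bounds are Borel conditions on Taylor coefficients. The superlevel sets of the norms below are therefore Suslin sets.

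\subsection{Stationary metrics are flat}

\begin{lemma}\label{lem:flat}
Let $\|\cdot\|$ be a stationary, possibly degenerate, metric on $\ell$ over $\CC\setminus\EE$. Suppose that $\log\|e\|$ is subharmonic and not identically $-\infty$ for local frames $e$. Suppose also that, for every parameter,
\begin{equation}\label{eq:upper}
 \|\partial_\theta\|\leqslant C/\rho_\theta
\end{equation}
off a discrete set. Then the metric extends to a flat metric on $\ell$. Moreover, for the parameters $\theta_\pm$ of level $j$ in Proposition~\ref{prop:radius},
\begin{equation}\label{eq:lower}
 \limsup_{r\to\infty}\frac1r\,m_r^\pm\Bigl(\log^+\frac1{\|\partial_{\theta_\pm}\|}\Bigr)\leqslant8\varepsilon_j .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:upper} and Proposition~\ref{prop:radius}(i), the functions $\log\|e\|$ extend subharmonically across $\EE$. They define a stationary measure $\Theta=dd^c\log\|e\|\geqslant0$.

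Let $|\cdot|_j$ be a smooth metric on $\OO_j(-1)$, and put $w=\log(\|e\|/|e|_j)$. This is a function on $\CC$, and
\[
 dd^cw=\Theta-\gamma_j^*c_1(\OO_j(1))-\ZZ_j .
\]
By \eqref{eq:Birkhoff} and \eqref{eq:defect},
\[
 \lim_{r\to\infty}\frac{m_r(w)}r=2\bigl(\overline\Theta-e_j-\overline{\ZZ_j}\bigr)\geqslant2\overline\Theta .
\]

On the other hand, $w=\log\|\partial_{\theta_\pm}\|+\log|\theta_\pm|_j$. The last term is $o(r)$ in $L^1$ of the corresponding semicircle, because $v_\pm(\theta_\pm|_{\ell_j})=0$. So \eqref{eq:upper} and Proposition~\ref{prop:radius}(ii) give $\limsup m_r(w^+)/r\leqslant8\varepsilon_j$.

Thus $\overline\Theta\leqslant4\varepsilon_j$ for every $j$, and $\Theta=0$ almost surely. Since $m_r(w)\geqslant-o(r)$, the negative part of $w$ obeys the same bound as the positive part. This gives \eqref{eq:lower}.
\end{proof}

A flat metric on $\ell$ has a global holomorphic frame $e$ of norm one, unique up to a constant phase. In each of the next two subsections we construct such a metric, together with a fiber coordinate $\zeta$ that vanishes along the curve and has $d\zeta(e)=1$. It will be stationary up to the same phase, and holomorphic in $(z,s)$ in the charts of Proposition~\ref{prop:radius}(i).

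In this coordinate the surface is a series $\sum b_k(z)\zeta^k$ with entire coefficients. Let $R(z)>0$ be its Hartogs radius, that is, its radius of convergence locally uniformly near $z$. We shall prove that there are constants $c,n_2>0$ such that, for every parameter and off a discrete set,
\begin{equation}\label{eq:R}
 R\geqslant c\bigl(\rho_\theta\|\partial_\theta\|\bigr)^{n_2}.
\end{equation}

\subsection{Case 1: some fiber carries a square-integrable form}
Suppose that some $\cR_z^0$ has a nonzero $L^2$ holomorphic $1$-form. Let $m$ be the least vanishing order at $\sigma(z)$ of such a form, over all $z\notin\EE$. By ergodicity, this case and the integer $m$ are almost surely independent of $f$.

In a local fiber coordinate $s$, let $\xi_z$ be the coefficient of $s^m\,ds$, viewed as a functional on the $L^2$ forms. The lower coefficients vanish identically. So the formula
\[
 \|\partial/\partial s\|=\|\xi_z\|^{1/(m+1)}
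\]
defines a metric on $\ell$. Its logarithm is subharmonic by Lemma~\ref{lem:Bergman}.

Pull a form of norm one back to the punctured disc of Lemma~\ref{lem:discs}. The pullback has norm at most one, so it extends across the punctures. Its $k$th coefficient is then at most $C\sqrt{k+1}\,\rho_\theta^{-k-1}$. This proves \eqref{eq:upper}, and the metric is flat.

Rescale $s$ so that $\partial/\partial s=e$ along the curve. Let $\alpha_z=(s^m+\cdots)\,ds$ be the extremal form of norm one. By Lemma~\ref{lem:Bergman}, its coefficients are holomorphic off $\EE$. By the bounds just obtained they extend across $\EE$, and the series converges locally uniformly. Put
\[
 \zeta=\Bigl((m+1)\int_0^s\alpha_z\Bigr)^{1/(m+1)}=s+O(s^2).
\]

To prove \eqref{eq:R}, return to the coordinate $s$ of a parameter $\theta$. Take $\rho<\rho_\theta(z)$, and put $s'=s/\rho$ and $\delta=\rho\|\partial_\theta\|\leqslant C$. The function $(\zeta/s')^{m+1}$ is bounded by a constant on $|s'|\leqslant1/2$, and has modulus $\delta^{m+1}$ at $0$. On $|s'|\leqslant c\,\delta^{m+1}$ it is therefore close to its central value, in relative terms. So $\zeta$ has an inverse on a disc of radius $c'\delta^{m+2}$. These bounds are locally uniform in $z$, and \eqref{eq:R} follows.

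\subsection{Case 2: no fiber carries a square-integrable form}
A Riemann surface with no nonzero $L^2$ holomorphic form is planar, since a handle carries a nonzero $L^2$ harmonic form \cite{AhlforsSario}. It is therefore a domain in $\PP^1$, and its complement is polar. Moreover, $L^2$ holomorphic functions extend across closed polar sets. For the last two facts see \cite[Section~VI]{Carleson}.

So for $z\notin\EE$ there is an embedding $t\colon\cR_z^0\to\PP^1$ with polar complement and with a pole at $\sigma(z)$. Consider the forms that have at most a double pole at $\sigma(z)$ and are $L^2$ away from it. They are exactly the multiples of $dt$. In particular, $t$ is unique up to an affine map.

\emph{Holomorphic dependence.}
Normalize $t=1/s+a_1(z)s+a_2(z)s^2+\cdots$. We show that the $a_k$ are holomorphic; compare \cite{Yamaguchi,Ohsawa}. Work over a small disc about $z_0\notin\EE$, and consider the function $q=P_1-P_1(f(z))$ on $\cR$. For small $\delta>0$, put
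\[
 \phi=4\log\max(|q|,\delta)
\]
on the sheet of $\{|q|<2\delta\}$ that contains $\sigma$, and $\phi=4\log|q|$ elsewhere. This weight is plurisubharmonic. On $\cR_z^0$, the forms of finite weighted norm are the multiples of $q^2dt$.

Extend $q^2dt$ from the fiber over $z_0$ by the $L^2$ extension theorem. For almost every nearby $z$, the extension restricts to a nonzero multiple of $q^2dt$. So $a_k$ agrees with a holomorphic function at $z_0$ and almost everywhere near $z_0$. As $z_0$ is arbitrary, $a_k$ is holomorphic off $\EE$.

By Lemma~\ref{lem:discs}, $t$ is univalent on $|s|<\rho_\theta$. The area theorem gives $|a_k|\leqslant\rho_\theta^{-k-1}$, so $t$ extends across $\EE$. By Koebe's theorem, the image of this disc contains $\{|t|>2/\rho_\theta\}$.

\emph{A canonical origin for $t$.}
For $c\in\CC$, expand the surface in the coordinate $1/(t-c)$. Let $\lambda(z,c)$ be the reciprocal of the Hartogs radius. Then $\log\lambda$ is plurisubharmonic in $(z,c)$.

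For $z\notin\EE$, the map $\Psi$ on $\cR_z^0$ has at least two nonremovable singularities $c_0,c_1$. Otherwise it would give an entire curve in a fiber of $u$, contrary to (H2). Hence $|c_i|\leqslant2/\rho_\theta$ and
\begin{equation}\label{eq:lambda}
 \max\bigl(|c-c_0|,|c-c_1|\bigr)\leqslant\lambda(z,c)\leqslant|c|+2/\rho_\theta .
\end{equation}
So the entire functions of $c$ that are square-integrable against $\lambda^{-5}$ are exactly the affine ones. Let $\xi_z$ be the coefficient of $c$. Writing $dA$ for area measure, we have
\[
 \|\xi_z\|^{-2}=\int_\CC|c-b(z)|^2\lambda(z,c)^{-5}\,dA(c),
\]
where $b(z)$ is the barycentre of $\lambda^{-5}dA$.

Replacing $t$ by $at+a'$ multiplies $\partial/\partial s$ by $a$ and $\|\xi_z\|^2$ by $|a|$. So $\|\partial/\partial s\|=\|\xi_z\|^2$ defines a metric on $\ell$. Its logarithm is subharmonic by Lemma~\ref{lem:Bergman}.

By \eqref{eq:lambda}, the displayed integral is at least a constant times $\rho_\theta$, which is \eqref{eq:upper}. Also by \eqref{eq:lambda}, the measure $\lambda^{-5}dA$ has mass at least a constant times $\rho_\theta^3$. Its first moment over $\{|c|>4/\rho_\theta\}$ is at most $C\rho_\theta^2$. Hence
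\begin{equation}\label{eq:barycentre}
 |b|\leqslant C/\rho_\theta .
\end{equation}

Lemma~\ref{lem:flat} shows that the metric is flat. Rescale $t$ so that $\|\xi_z\|=1$. The extremal function is then $c-b(z)$. So $b$ is holomorphic by Lemma~\ref{lem:Bergman}, and it extends across $\EE$ by \eqref{eq:barycentre}. Put $\zeta=1/(t-b)$. Then \eqref{eq:lambda} and \eqref{eq:barycentre} give \eqref{eq:R} with $n_2=1$.

\subsection{The radius is constant}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
In either case, $w=-\log R$ is stationary, and it is subharmonic or identically $-\infty$. Apply \eqref{eq:R} with $\theta_+$ on the upper half-plane and $\theta_-$ on the lower one. Proposition~\ref{prop:radius}(ii) and \eqref{eq:lower} give
\[
 \limsup_{r\to\infty}\frac{m_r(w^+)}r\leqslant24\,n_2\,\varepsilon_j
\]
for every $j$. Thus $m_r(w^+)=o(r)$.

If $w\not\equiv-\infty$, Jensen's formula and \eqref{eq:Birkhoff} show that $dd^cw$ has intensity zero. So $w$ is harmonic almost surely, and the growth bound makes it constant. In both situations $\sum b_k(z)\zeta^k$ converges on $\CC\times\{|\zeta|<R\}$ for a constant $R>0$.

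The sum takes values in the closed subvariety $U\subset\CC^N$ and satisfies $u=e^{2\pi iz}$, by the identity theorem. It defines $\Phi_f$. Finally, $\kappa_f=|b_1|=|dP(e)|$ is stationary. It is not identically zero, because $dP_1|_\ell\neq0$.
\end{proof}

\section{The role of the hypotheses}\label{sec:role}

Theorem~\ref{thm:GHX} serves only to verify (H2). Without it, the argument shows the following. If $U$ is affine, of log general type and has $b_1(U)>0$, then either $U$ is hyperbolically embedded or some stratum contains an algebraically degenerate entire curve.

The paper stops short of the full conjectures in three respects. The unit supplies a common parameter for all the curves, so the complement of an irreducible surface is not covered. The compactness of $\MM$ requires hyperbolic boundary strata and the absence of degenerate curves, so we do not obtain algebraic degeneracy in total degrees five and six. The constant $\mathcal A$ comes from a compactness argument and is not effective. The very-general condition in Theorem~\ref{thm:Kobayashi} enters only through the algebraic hypothesis of Theorem~\ref{thm:Lang}.

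\end{document}
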